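\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title{On the Erd\H{o}s--Woods problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost every positive integer $x$ is determined, among all positive integers, by the set of prime divisors of $x$ and the set of prime divisors of $x+1$. If $k\geqslant 3$ consecutive integers are used, then only $O(X^{2/k+\varepsilon})$ integers $x\leqslant X$ fail to be determined. We also prove that $k=(\log 3x)^{O(1)}$ suffices for every $x$. This improves the bound $\exp(O(\sqrt{\log x\log\log x}))$ of Balasubramanian, Shorey and Waldschmidt.
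\end{abstract}

\maketitle

\section{Introduction}

Suppose that we are told which primes divide each of $x,x+1,\ldots,x+k-1$, but not their exponents. Can we recover the positive integer $x$? The Erd\H{o}s--Woods conjecture asserts that for some fixed $k$ the answer is always yes. Erd\H{o}s \cite{Erd80} asked whether $k=3$ is enough. Woods \cite{Woo81} showed that the conjecture is equivalent to a positive answer to Julia Robinson's question on the definability of arithmetic from successor and coprimality.

Write $\rad(m)$ for the product of the distinct primes dividing $m$. We call $(x,y)$ a \emph{$k$-pair} if $x<y$ are positive integers and
\[ \rad(x+i)=\rad(y+i)\quad\text{for } 0\leqslant i<k. \]
Let $E_k(X)$ be the number of positive integers up to $X$ that belong to some $k$-pair, with no restriction on the size of the other member. Every $x\geqslant2$ belongs to the $1$-pair $(x,x^2)$. The known $2$-pairs are $(75,1215)$ and $(2^m-2,2^m(2^m-2))$ for $m\geqslant 2$, and no $3$-pair is known. See Hercher \cite{Her25} for a recent computer search.

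In 1989, Balasubramanian, Shorey and Waldschmidt \cite{BSW89} used linear forms in logarithms to show that a $k$-pair with $x\geqslant3$ satisfies
\begin{equation}\label{BSW}
\log k\ll(\log x\log\log x)^{1/2}.
\end{equation}
They also gave lower bounds for $y-x$. To our knowledge \eqref{BSW} has not been improved (see the survey \cite[Section 7]{ST16}), and $E_k(X)=o(X)$ has not been proved for any fixed $k$. The difficulty in both questions is that $y$ may be enormous compared with $x$. For a related counting problem in which both integers are at most $X$, see Lebowitz-Lockard \cite{LL25}.

Much more is known conditionally. The $abc$ conjecture implies that there are only finitely many $3$-pairs \cite{Lan93,BLSW96}, and Shorey and Tijdeman \cite{ST16} deduced from Baker's explicit form of it that there are none.

Our first theorem solves the problem for almost all integers, with the least possible $k$.

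\begin{theorem}\label{thm1}
We have
\[ E_2(X)=o(X)\quad\text{as } X\to+\infty. \]
Moreover, for every integer $k\geqslant3$ and every $\varepsilon>0$,
\[ E_k(X)\ll_{k,\varepsilon}X^{2/k+\varepsilon}. \]
\end{theorem}

Our second theorem replaces the right hand side of \eqref{BSW} by $\log\log x$, under a weaker hypothesis.

\begin{theorem}\label{thm2}
There is an effectively computable absolute constant $C$ with the following property. If $x<y$ are positive integers and every prime divisor of $y+i$ divides $x+i$ for $0\leqslant i<k$, then
\[ k\leqslant(\log 3x)^{C}. \]
In particular, every positive integer $x$ is determined by $\rad(x),\ldots,\rad(x+k-1)$ as soon as $k>(\log 3x)^C$.
\end{theorem}

We do not prove the Erd\H{o}s--Woods conjecture itself, which asks for a fixed $k$ and no exceptions.

Both proofs regard $x$ and $y$ as two $p$-adic approximations to $-i$, for all $p\mid x+i$ and all $i$ at once. We compare them by the auxiliary polynomial method of Thue and Siegel, with $x$ serving as an anchor in the sense of Bombieri \cite{Bom82}. The exponents of the primes in $y+i$ are unknown and may be very unequal, so the task is to control their total contribution.

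For Theorem \ref{thm1} we attach to each $k$-pair a number $\sigma$ that measures how evenly these exponents are distributed. If $\sigma$ exceeds $1$ by a fixed amount, then $(x,y)$ lies on a fixed algebraic curve (Lemma \ref{key}). A conclusion of this kind is familiar from the work of Corvaja and Zannier \cite{CZ05} on $S$-units, but here the set of primes varies. Otherwise, a large part of some product $(y+i)(y+j)$ is made of primes whose product is at most about $x^{2/k}$, and a quantitative form of Ridout's theorem leaves few choices for $y$. For $k=2$ this just fails to save anything, and we finish by describing the borderline pairs. The proof of Theorem \ref{thm2} is elementary. It sums the estimate of Lemma \ref{uniform} over all levels of the exponents.

\section{Preliminary lemmas and notations}

We write $\ord_p(m)$ for the exponent of the prime $p$ in $m$. For a finite set $T$ of primes, $[m]_T=\prod_{p\in T}p^{\ord_p(m)}$. For $F\in\mathbb{Z}[U,V]$, let $H(F)$ be the largest absolute value of a coefficient of $F$, and let
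\[ F_{a,b}=\frac{1}{a!\,b!}\frac{\partial^{a+b}F}{\partial U^a\partial V^b}\in\mathbb{Z}[U,V]. \]
We will use the standard estimate, uniform in $r$,
\begin{equation}\label{rankin}
\#\{m\leqslant X:\rad(m)=r\}\leqslant X^{\varepsilon}\prod_{p\mid r}\frac1{p^{\varepsilon}-1}\ll_\varepsilon X^{\varepsilon}.
\end{equation}

\begin{lemma}[Siegel]\label{siegel}
A system of $N_0$ homogeneous linear equations in $N>N_0$ unknowns, with integer coefficients of absolute value at most $B$ (where $B\geqslant1$), has a nonzero integer solution with entries of absolute value at most $(NB)^{N_0/(N-N_0)}$.
\end{lemma}

\begin{proof}
See \cite[Lemma 2.9.1]{BG06}.
\end{proof}

\begin{lemma}[Bugeaud and Evertse]\label{ridout}
For every $\varepsilon>0$ there is a constant $C_\varepsilon$, depending only on $\varepsilon$, with the following property. Let $S_1,S_2$ be disjoint finite sets of primes, and let $f_\infty$ and $f_p$ $(p\in S_1\cup S_2)$ be non-negative real numbers with sum $2+\varepsilon$. Then the points $(a,b)\in\mathbb{Z}^2$ with $b>\max\{2,2^{4/\varepsilon}\}$ and
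\[ \left|1-\frac ab\right|\leqslant b^{-f_\infty},\qquad |a|_p\leqslant b^{-f_p}\quad(p\in S_1),\qquad |b|_p\leqslant b^{-f_p}\quad(p\in S_2) \]
lie on at most $C_\varepsilon$ lines through the origin.
\end{lemma}

\begin{proof}
Take $\xi=1$ in \cite[Corollary 5.2]{BE08}.
\end{proof}

\begin{corollary}\label{cor}
Let $h$ be a positive integer and $0<\varepsilon\leqslant1$. There is a constant $K=K(h,\varepsilon)$ such that, for every set $T$ of $s$ primes, at most $K^{s+1}$ positive integers $z$ satisfy $[z(z+h)]_T\geqslant z^{1+\varepsilon}$.
\end{corollary}

\begin{proof}
We use Mahler's division into approximation classes. We may assume that $s\geqslant1$ and that $z$ is large in terms of $h$ and $\varepsilon$. Put $b=z+h$ and $w_p=\max\{\ord_p(z),\ord_p(b)\}$. Since $\gcd(z,b)\leqslant h$, we have
\[ b^{1+3\varepsilon/4}\leqslant\prod_{p\in T}p^{w_p}\leqslant b^2,\qquad \left|1-\frac zb\right|\leqslant b^{-1+\varepsilon/4}. \]
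Let $Q=\lceil4s/\varepsilon\rceil$ and $n_p=\lfloor Qw_p\log p/\log b\rfloor$. Then $1+\varepsilon/2\leqslant\sum_{p\in T}n_p/Q\leqslant2$. Let $S_1$ be the set of $p\in T$ with $w_p=\ord_p(z)$, and let $S_2=T\setminus S_1$. There are at most $2^s\binom{2Q+s}{s}\leqslant4^{Q+s}$ possibilities for $S_1$ and $(n_p)_{p\in T}$. For each of them, apply Lemma \ref{ridout} with $\varepsilon/4$ in place of $\varepsilon$, with $f_\infty=1-\varepsilon/4$, and with numbers $0\leqslant f_p\leqslant n_p/Q$ whose sum is $1+\varepsilon/2$. The result follows, since the points $(z,z+h)$ lie on distinct lines through the origin.
\end{proof}

\begin{lemma}\label{curve}
Let $\Phi\in\mathbb{Z}[U,V]$ be nonzero and $\varepsilon>0$. The number of $x\leqslant X$ for which there is a $2$-pair $(x,y)$ with $\Phi(x,y)=0$ is $O_{\Phi,\varepsilon}(X^\varepsilon)$.
\end{lemma}

\begin{proof}
We may assume that $\Phi$ is irreducible over $\mathbb{Q}$ and that infinitely many $x$ occur. Then the curve $\Phi=0$ is absolutely irreducible, and neither coordinate is constant on it. By Siegel's theorem on integral points \cite[Section 7.3]{BG06}, its smooth projective model has genus $0$ and one or two points at infinity. We discard the finitely many singular points.

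If there are two points at infinity, then $x=f(t)$ and $y=g(t)$, where $f,g$ are fixed Laurent polynomials over a number field and $t$ lies in this field. Each of $t=0$ and $t=\infty$ is a pole of $f$ or of $g$. As $x$ and $y$ are integers, $t$ is an $S$-unit for a fixed finite set $S$ of places. Its logarithmic height is $O(\log X)$, so there are $(\log X)^{O(1)}$ choices for $t$.

If there is one point at infinity, it is rational, and $x=f(t)$, $y=g(t)$ with fixed non-constant $f,g\in\mathbb{Q}[t]$ and a rational parameter $t$. The denominator of $t$ is bounded, so after rescaling we have $t\in\mathbb{Z}$ and $|t|\ll X$. Also $f\ne g$, because $x<y$.

Suppose that $f+i$ and $g+i$ have the same set of complex roots for both $i=0$ and $i=1$. Say $n=\deg f\geqslant\deg g$, the other case being symmetric. Since $\deg f'=n-1$, the polynomial $f(f+1)$ has at least $n+1$ distinct roots. They are all roots of $f-g$, which is impossible. Hence, for some $i\in\{0,1\}$, a non-constant irreducible polynomial $\phi\in\mathbb{Z}[t]$ divides one of $f+i$, $g+i$ in $\mathbb{Q}[t]$ and is coprime to the other. Outside a fixed finite set of primes, any prime divisor of the integer $\phi(t)$ would then divide exactly one of $x+i$ and $y+i$. So $\phi(t)$ is composed of primes from that finite set, and again there are $(\log X)^{O(1)}$ choices for $t$.
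\end{proof}

The next lemma is a form of the classical Wronskian argument of Thue and Siegel.

\begin{lemma}\label{zero}
Let $F\in\mathbb{Z}[U,V]$ be nonzero, with $\deg_UF\leqslant m$ and $\deg_VF\leqslant n$. Let $x\geqslant2$ and $y>H(F)$ be integers. Then $F_{j,0}(x,y)\neq0$ for some integer $j$ with
\[ 0\leqslant j\leqslant n+(n+1)\frac{\log(2^{m+1}H(F))}{\log x}. \]
\end{lemma}

\begin{proof}
A nonzero integer root of a nonzero polynomial in $\mathbb{Z}[V]$ divides its lowest nonzero coefficient. Since $y>H(F)$, the polynomial $F(U,y)$ is therefore nonzero. Let $j$ be its order of vanishing at $U=x$. We may assume that $j>n$.

Write $F=\sum_bf_b(U)V^b$, and choose among the $f_b$ a basis $g_1,\ldots,g_r$ of their span over $\mathbb{Q}$. Then $r\leqslant n+1$, and
\[ W=\det\left(g_s^{(l)}/l!\right)_{0\leqslant l<r,\ 1\leqslant s\leqslant r} \]
is a nonzero element of $\mathbb{Z}[U]$. In each column, the absolute values of the coefficients of all entries add up to at most $H(F)\sum_{a\leqslant m}2^a$. Thus $H(W)\leqslant(2^{m+1}H(F))^{n+1}$.

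Replacing a suitable $g_s$ by $F(U,y)$ multiplies $W$ by a nonzero constant. So $(U-x)^{j-n}$ divides $W$ in $\mathbb{Z}[U]$, and $x^{j-n}$ divides the lowest nonzero coefficient of $W$. Hence $x^{j-n}\leqslant H(W)$.
\end{proof}

From here to the end of the proof of Lemma \ref{key}, the integer $k\geqslant2$ is fixed. Note that $x\geqslant 2$ in every $k$-pair.

\begin{definition}\label{def}
Let $(x,y)$ be a $k$-pair and $0\leqslant i<k$. Let $P_i$ be the set of prime divisors of $x+i$. For $p\in P_i$ we put
\[ \alpha_p=\frac{\log p}{\log(x+k)},\qquad \beta_{i,p}=\frac{\ord_p(y+i)\log p}{\log(y+i)},\qquad \gamma_{i,p}=\sum_{q\in P_i}\min\{\alpha_p\beta_{i,q},\,\alpha_q\beta_{i,p}\}. \]
We define
\[ \sigma_i=\sum_{p\in P_i}\gamma_{i,p},\qquad \sigma=\sum_{i=0}^{k-1}\sigma_i. \]
For $T\subset P_i$, write $\alpha(T)=\sum_{p\in T}\alpha_p$ and $\beta_i(T)=\sum_{p\in T}\beta_{i,p}$. The pair is called \emph{$(\theta,\varepsilon)$-concentrated} if there are indices $i\ne j$ and sets $T_i\subset P_i$, $T_j\subset P_j$ with
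\[ \alpha(T_i)+\alpha(T_j)\leqslant\theta,\qquad \beta_i(T_i)+\beta_j(T_j)\geqslant1+\varepsilon. \]
\end{definition}

We have $\alpha(P_i)\leqslant1$ and $\beta_i(P_i)=1$, so $\gamma_{i,p}\leqslant\min\{\alpha_p,\beta_{i,p}\}$. On each $P_i$ we fix a total order $\prec$ along which $\beta_{i,p}/\alpha_p$ is non-increasing. If $q\prec p$, then $\alpha_q\beta_{i,p}\leqslant\alpha_p\beta_{i,q}$. Therefore
\begin{equation}\label{GR}
\sigma_i=G_i+2R_i,\quad\text{where}\quad G_i=\sum_{p\in P_i}\alpha_p\beta_{i,p},\quad R_i=\sum_{\substack{p,q\in P_i\\ q\prec p}}\alpha_q\beta_{i,p}.
\end{equation}

\begin{lemma}\label{conc}
Fix $\theta>0$ and $0<\varepsilon<1$.
\begin{enumerate}
\item[(a)] A $k$-pair with $G_i+R_i+G_j+R_j\leqslant(1-\varepsilon)\theta$ for some $i\neq j$ is $(\theta,\varepsilon)$-concentrated.
\item[(b)] At most $X^{\theta+o(1)}$ integers $x\leqslant X$ are the smaller member of a $(\theta,\varepsilon)$-concentrated $k$-pair.
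\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $A_{i,p}=\alpha(\{q\in P_i:q\preceq p\})$, so that $\sum_p\beta_{i,p}A_{i,p}=G_i+R_i$. Choose $\tau$ uniformly at random in $[0,\theta]$, and let
\[ T_i=\{p\in P_i:A_{i,p}\leqslant\tau\},\qquad T_j=\{p\in P_j:A_{j,p}\leqslant\theta-\tau\}. \]
Then $\alpha(T_i)+\alpha(T_j)\leqslant\theta$. A prime $p\in P_i$ lies in $T_i$ with probability at least $1-A_{i,p}/\theta$, and likewise for $j$. So the mean of $\beta_i(T_i)+\beta_j(T_j)$ is at least $2-(G_i+R_i+G_j+R_j)/\theta\geqslant1+\varepsilon$.

(b) Take $i<j$ and $T_i,T_j$ as in Definition \ref{def}. Put $T=T_i\cup T_j$, $z=y+i$ and $h=j-i$. Then
\[ \prod_{p\in T}p\leqslant(X+k)^\theta,\qquad [z(z+h)]_T\geqslant z^{1+\varepsilon}. \]
There are $O(X^\theta)$ choices for $(i,j,T)$, and $\#T=O(\log X/\log\log X)$. By Corollary \ref{cor}, each choice allows at most $X^{o(1)}$ values of $y$. Since $\rad(x)=\rad(y)$, each $y$ allows at most $X^{o(1)}$ values of $x\leqslant X$, by \eqref{rankin}.
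\end{proof}

The number $\sigma_i$ has a geometric meaning, which tells us how the auxiliary polynomial should vanish.

\begin{lemma}\label{area}
The set
\[ \Omega_i=\{(s,t)\in\mathbb{R}_{\geqslant0}^2:\ \alpha_ps+\beta_{i,p}t<\gamma_{i,p}\text{ for some }p\in P_i\} \]
is contained in $[0,1]^2$ and has area $\sigma_i/2$.
\end{lemma}

\begin{proof}
The inclusion follows from $\gamma_{i,p}\leqslant\min\{\alpha_p,\beta_{i,p}\}$. List $P_i$ as $p_1\prec\cdots\prec p_r$, and put
\[ v_l=\Big(\sum_{h>l}\beta_{i,p_h},\ \sum_{h\leqslant l}\alpha_{p_h}\Big),\qquad 0\leqslant l\leqslant r. \]
Both $v_{l-1}$ and $v_l$ lie on the line $\alpha_{p_l}s+\beta_{i,p_l}t=\gamma_{i,p_l}$. By the choice of the order, the broken line $v_0v_1\cdots v_r$ is the graph of a convex decreasing function on $[0,1]$, which is the maximum of its affine pieces. So $\Omega_i$ is the part of the quadrant strictly below this graph. Up to boundaries, it is the disjoint union of the triangles with vertices $0,v_{l-1},v_l$. The $l$-th triangle has area $\frac12|\det(v_l,v_l-v_{l-1})|=\frac12\gamma_{i,p_l}$.
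\end{proof}

We come to the main step in the proof of Theorem \ref{thm1}.

\begin{lemma}\label{key}
Let $\delta>0$. There are a number $x_0$ and a nonzero polynomial $\Phi\in\mathbb{Z}[U,V]$, depending only on $k$ and $\delta$, such that $\Phi(x,y)=0$ for every $k$-pair with $x\geqslant x_0$ and $\sigma\geqslant1+\delta$.
\end{lemma}

\begin{proof}
In this proof the implied constants depend only on $k$ and $\delta$. Let $d$ be the least positive integer for which $\kappa=(1+\delta)^{-1/2}+6k/d$ is less than $1$. Put
\[ u=\frac{\log y}{\log x}>1,\qquad\lambda=\sigma^{-3/4}<1. \]
We look for a linear combination $F$ of the monomials $U^aV^b$ with $a/u+b\leqslant d$ such that
\begin{equation}\label{vanish}
F_{a,b}(-i,-i)=0\quad\text{whenever } 0\leqslant i<k\text{ and }\Big(\frac{a}{\lambda ud},\frac{b}{\lambda d}\Big)\in\Omega_i.
\end{equation}
The number $N$ of unknowns satisfies $ud^2/2\leqslant N\leqslant(ud+1)(d+1)$.

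For a given $i$, at most $ud+d+1\leqslant3ud$ of the conditions have $ab=0$. For each of the others, the square $[a-1,a]\times[b-1,b]$ lies in the dilate of $\Omega_i$ by the factors $\lambda ud$ and $\lambda d$. By Lemma \ref{area}, the total number of conditions is at most
\[ \frac12\lambda^2\sigma ud^2+3kud=\Big(\sigma^{-1/2}+\frac{6k}{d}\Big)\frac{ud^2}2\leqslant\kappa N. \]
Their coefficients are integers of absolute value at most $(2k)^{2ud}$. So Lemma \ref{siegel} gives a nonzero $F\in\mathbb{Z}[U,V]$ satisfying \eqref{vanish}, with $\log H(F)=O(u)$.

For $x_0$ large we have $H(F)<x^u=y$. Let $j\geqslant0$ be least with $F_{j,0}(x,y)\ne0$. By Lemma \ref{zero}, it exists and
\begin{equation}\label{jupper}
j\leqslant d+O(u/\log x).
\end{equation}
Every monomial of $F$ is at most $y^d$ at $(x,y)$, so
\begin{equation}\label{upper}
\log|F_{j,0}(x,y)|\leqslant d\log y+O(u).
\end{equation}

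Now let $p\in P_i$. Taylor's formula gives
\[ F_{j,0}(x,y)=\sum_{a\geqslant j}\sum_{b\geqslant0}\binom ajF_{a,b}(-i,-i)(x+i)^{a-j}(y+i)^b. \]
By \eqref{vanish}, each nonzero term has $\alpha_pa/u+\beta_{i,p}b\geqslant\lambda d\gamma_{i,p}$. The $p$-adic order of such a term, multiplied by $\log p$, is at least $(a-j)\alpha_p\log x+b\beta_{i,p}\log y$. Hence
\[ \ord_p(F_{j,0}(x,y))\log p\geqslant\lambda d\gamma_{i,p}\log y-j\alpha_p\log x. \]
A prime $p>k$ lies in at most one $P_i$, and the primes $p\leqslant k$ contribute $O(1/\log x)$ to $\sigma$, because $\gamma_{i,p}\leqslant\alpha_p$. Summing over the primes $p>k$, we get
\begin{equation}\label{lower}
\log|F_{j,0}(x,y)|\geqslant\sigma^{1/4}d\log y-kj\log x-O(u).
\end{equation}

Compare \eqref{upper} with \eqref{lower} and divide by $\log y$. This gives
\[ \big((1+\delta)^{1/4}-1\big)d\leqslant\frac{kj}{u}+O\Big(\frac1{\log x}\Big). \]
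Thus $j\gg u$ if $x_0$ is large. In particular $j\ne0$, which means that $F(x,y)=0$. Also, \eqref{jupper} now forces $u=O(1)$ if $x_0$ is large, so the degree and the height of $F$ are bounded. We take for $\Phi$ the product of the finitely many nonzero polynomials within these bounds.
\end{proof}

For Theorem \ref{thm2} we need an estimate of the same kind in which the number of consecutive integers may grow with $x$.

\begin{lemma}\label{uniform}
Let $t,M$ and $x<y$ be positive integers with $\log x\geqslant48t\log(4t)$. Let $D_0,\ldots,D_{t-1}$ be pairwise coprime positive integers such that $D_i\mid x+i$ and $D_i^M\mid y+i$. Then their product $D$ satisfies
\[ \log D\leqslant10\Big(\frac{t\log x\log y}{M}\Big)^{1/2}. \]
\end{lemma}

\begin{proof}
Put $u=\log y/\log x$ and $\nu=(tM/u)^{1/2}$. The claimed bound equals
\[ \frac{10t\log x}{\nu}=\frac{10\nu\log y}{M}. \]
We have $\log D\leqslant2t\log x$ and $M\log D\leqslant2t\log y$. Since $D\mid y-x$, we also have $\log D\leqslant\log y$. These three inequalities settle the cases $\nu\leqslant1$, $\nu\geqslant t$ and $\nu\geqslant M/8$ respectively. So assume that $1<\nu<\min\{t,M/8\}$.

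Let $m=\lfloor u\nu\rfloor$ and $n=\lfloor2\nu\rfloor$. We look for $F$ with $\deg_UF\leqslant m$ and $\deg_VF\leqslant n$ such that
\begin{equation}\label{vanish2}
F_{a,0}(-i,-i)=0\quad\text{for }0\leqslant a<M,\ 0\leqslant i<t.
\end{equation}
These are $tM$ equations with coefficients of absolute value at most $(2t)^{m+n}$. The number of unknowns $N=(m+1)(n+1)$ satisfies $2tM=2u\nu^2<N\leqslant2^{m+n}$. By Lemma \ref{siegel}, there is a nonzero integral solution with $H(F)\leqslant H_0=(4t)^{m+n}$. Since $\nu<t$, we have
\[ \log H_0\leqslant3u\nu\log(4t)<\log y. \]
We also have $2^{m+1}\leqslant(4t)^{u\nu}$ and $n+1\leqslant3\nu$. Lemma \ref{zero} therefore provides $j$ with $F_{j,0}(x,y)\neq0$ and
\[ j\leqslant2\nu+\frac{12u\nu^2\log(4t)}{\log x}=2\nu+\frac{12tM\log(4t)}{\log x}\leqslant\frac M2. \]

For each $i$ we have $F_{j,0}(x,y)\equiv F_{j,0}(x,-i)\pmod{D_i^M}$. By \eqref{vanish2}, $(U+i)^{M-j}$ divides $F_{j,0}(U,-i)$ in $\mathbb{Z}[U]$. So $D_i^{M-j}$ divides $F_{j,0}(x,y)$. As the $D_i$ are pairwise coprime,
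\[ D^{M/2}\leqslant|F_{j,0}(x,y)|\leqslant N2^mH_0\,x^my^n\leqslant H_0^2\,y^{3\nu}\leqslant y^{5\nu}. \]
This is the required inequality.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Fix $k\geqslant2$. We first dispose of the larger members of $k$-pairs. If $(x,y)$ is a $k$-pair with $y\leqslant X$, then every prime dividing some $y+i$ divides $y-x$. So $\prod_{i<k}\rad(y+i)\ll_kX$, and some $y+i$ has radical $O_k(X^{1/k})$. By \eqref{rankin}, there are at most $X^{1/k+o(1)}$ such $y$.

It remains to count the smaller members $x\leqslant X$. For each of them we choose one partner $y$ and use the notation of Definition \ref{def}. By Lemmas \ref{key} and \ref{curve}, for every fixed $\delta>0$,
\begin{equation}\label{few}
\text{at most } X^{o(1)} \text{ of these } x \text{ have } \sigma\geqslant1+\delta.
\end{equation}

Let $0<\delta<1$ and suppose that $\sigma<1+\delta$. Then $\sigma_i+\sigma_j\leqslant2(1+\delta)/k$ for some $i\ne j$. By \eqref{GR} and Lemma \ref{conc}(a), the pair is $(\theta,\delta)$-concentrated with
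\[ \theta=\frac2k\cdot\frac{1+\delta}{1-\delta}. \]
Lemma \ref{conc}(b) now gives $E_k(X)\leqslant X^{\theta+o(1)}$. Since $\delta$ can be taken arbitrarily small, the second assertion of the theorem follows.

From now on $k=2$. Fix $0<\eta\leqslant10^{-3}$ and put $\rho=\eta^{1/3}$, so that $\eta\leqslant\rho/100$. We claim that, for $X$ large in terms of $\eta$,
\begin{equation}\label{claim}
\#\{x\in(X/2,X]:\ (x,y)\text{ is a $2$-pair for some }y\}\ll\rho X,
\end{equation}
with an absolute implied constant. Summing over dyadic intervals and letting $\eta\to0$ will then give $E_2(X)=o(X)$.

By \eqref{few} and Lemma \ref{conc}(b), after discarding $o(X)$ integers $x$ we may assume that $\sigma<1+\eta^2$ and that the pair is not $(1-\eta^2/2,\eta^2/2)$-concentrated. Put $G=G_0+G_1$ and $R=R_0+R_1$. Then $G+2R<1+\eta^2$ by \eqref{GR}, and $G+R>1-\eta^2$ by Lemma \ref{conc}(a). Hence
\begin{equation}\label{border}
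R<2\eta^2,\qquad1-3\eta^2<G<1+\eta^2.
\end{equation}

For $i=0,1$, let $p_i$ be the first prime of $P_i$, in the order $\prec$, for which $\alpha(\{q\in P_i:q\preceq p_i\})\geqslant\eta$. If there is none, let $p_i$ be the last prime of $P_i$. Let $T_i$ and $T_i'$ be the sets of primes of $P_i$ before and after $p_i$. Then $\alpha(T_i)<\eta$. Each $p\in T_i'$ contributes at least $\eta\beta_{i,p}$ to $R_i$, so
\begin{equation}\label{tail}
\beta_0(T_0')+\beta_1(T_1')\leqslant R/\eta<2\eta.
\end{equation}
Thus the primes other than $p_0$ and $p_1$ contribute at most $4\eta$ to $G$, and \eqref{border} yields
\[ \alpha_{p_0}+\alpha_{p_1}\geqslant1-5\eta. \]

Suppose that $\alpha_{p_0}$ and $\alpha_{p_1}$ are both at most $1-3\eta$. If $\beta_0(T_0)\geqslant3\eta$, then by \eqref{tail}
\[ \alpha(T_0)+\alpha(T_1\cup\{p_1\})\leqslant1-\eta,\qquad\beta_0(T_0)+\beta_1(T_1\cup\{p_1\})\geqslant1+\eta, \]
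and the pair would be $(1-\eta^2/2,\eta^2/2)$-concentrated. So $\beta_0(T_0)<3\eta$, and in the same way $\beta_1(T_1)<3\eta$. By \eqref{tail} we get $\beta_{i,p_i}>1-5\eta$ for $i=0,1$, and therefore
\[ \alpha_{p_0}+\alpha_{p_1}\leqslant\frac{G}{1-5\eta}\leqslant1+6\eta. \]
We have shown that, for large $X$, either $x(x+1)$ has a prime divisor greater than $X^{1-4\eta}$, or
\begin{equation}\label{product}
p_0\mid x,\qquad p_1\mid x+1,\qquad X^{1-7\eta}\leqslant p_0p_1\leqslant X^{1+7\eta}.
\end{equation}
These conditions no longer involve $y$, and we count the integers $x$ that satisfy them.

By Mertens' theorem, there are $O(\rho X)$ integers $x\leqslant X$ for which $x(x+1)$ has a prime divisor in
\[ [X^{1/2-\rho},X^{1/2+\rho}]\cup[X^{1-2\rho},X+1]. \]
We discard them. For the remaining $x$, \eqref{product} holds. Write $\{p_0,p_1\}=\{p,q\}$ with $p<q$, and let $sq$ be the one of $x,x+1$ that is divisible by $q$. Since $p\leqslant X^{1/2+4\eta}$ and $q<X^{1-2\rho}$, we have
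\[ X^\rho<p<X^{1/2-\rho},\qquad pX^{-8\eta}\leqslant s\leqslant pX^{8\eta},\qquad sq\equiv\pm1\pmod p. \]
Given $p$ and $s$, the prime $q\leqslant2X/s$ lies in one of at most two reduced residue classes modulo $p$, and $2X/(sp)\geqslant X^\rho$. By the Brun--Titchmarsh inequality, there are $O(X/(sp\rho\log X))$ choices for $q$, and each gives at most two values of $x$. In the above ranges, $\sum_s1/s\ll\eta\log X$ and $\sum_p1/p\ll1/\rho$. So the number of remaining $x$ is
\[ \ll\frac{X}{\rho\log X}\cdot\eta\log X\cdot\frac1\rho=\rho X. \]
This proves \eqref{claim}, and with it Theorem \ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

All constants in this section are absolute and effectively computable. Since $\log3x\geqslant\log3>1$, we may assume that $k$ is large. Put
\[ L=\log(x+k),\qquad t=\Big\lfloor\frac{L}{50\log L}\Big\rfloor. \]
We will show that
\begin{equation}\label{goal}
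\log k\ll\log L.
\end{equation}
For this we may assume that $k>L^2$, so that $t<\sqrt k$.

Every prime $p\leqslant k$ divides some $y+i$ with $0\leqslant i<k$. It then divides $x+i$, and hence $y-x$. By Chebyshev's estimate, $\log y\geqslant k/2$.

Let $S_i$ be the largest divisor of $y+i$ composed of primes at most $k$. We bound $\prod_{i<k}S_i$ by a well-known argument of Erd\H{o}s. Given $p\leqslant k$, choose $i_0$ with $\ord_p(y+i_0)$ maximal. For $i\neq i_0$ we have $\ord_p(y+i)\leqslant\ord_p(i-i_0)$, and $\prod_{i\ne i_0}|i-i_0|$ divides $(k-1)!$. Hence
\[ \sum_{i=0}^{k-1}\log S_i\leqslant\log k!+\pi(k)\log(y+k)\ll\frac{k\log y}{\log k}. \]
The interval $[k/2,k)$ contains at least $k/(3t)$ disjoint blocks of $t$ consecutive integers. As $k$ is large, one of these blocks, say $h,\ldots,h+t-1$, satisfies $\sum_{i<t}\log S_{h+i}\leqslant\frac t2\log y$. With $x'=x+h$ and $y'=y+h$, we obtain
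\begin{equation}\label{mass}
\sum_{i=0}^{t-1}\sum_{p>k}\ord_p(y'+i)\log p\geqslant\frac t2\log y.
\end{equation}
Moreover, since $L\geqslant\log k$ is large,
\[ L\geqslant\log x'\geqslant L-\log2\geqslant48t\log(4t). \]

For a positive integer $M$ and $0\leqslant i<t$, let $D_{i,M}$ be the product of the primes $p>k$ with $p^M\mid y'+i$. For fixed $M$ these numbers are pairwise coprime, and $D_{i,M}\mid x'+i$ by the hypothesis of the theorem. They all equal $1$ when $M$ exceeds $Z=\log(y+k)/\log k$. The left hand side of \eqref{mass} is $\sum_{M\leqslant Z}\sum_{i<t}\log D_{i,M}$. Applying Lemma \ref{uniform} to $x',y'$ for each $M$, and using $\sum_{M\leqslant Z}M^{-1/2}\leqslant2\sqrt Z$, we find that
\[ \frac t2\log y\leqslant20\big(tLZ\log(y+k)\big)^{1/2}\leqslant40\Big(\frac{tL}{\log k}\Big)^{1/2}\log y. \]
Thus $\log k\leqslant6400L/t\ll\log L$, which is \eqref{goal}.

If $k>x$, then \eqref{goal} shows that $k$ is bounded. If $k\leqslant x$, it gives $k\leqslant(\log3x)^{O(1)}$. This proves the first assertion of Theorem \ref{thm2}. The last assertion follows by applying the first to a $k$-pair containing $x$, whose smaller member is at most $x$.

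\end{document}
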